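\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\OO{\mathcal{O}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\tu{\widetilde u}
\def\gd{\overline{\partial}}
\def\fe{\mathfrak{e}}

\begin{document}

\title[Large waves for a Wave-Klein-Gordon system]{On the stability of large waves for a Wave-Klein-Gordon coupled system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the smallness assumption on the wave component from the global regularity theorem of Ionescu and Pausader for a quasilinear Wave-Klein-Gordon system in 3D. It is replaced by hyperbolicity and an explicit one-sided condition on the radiation field. For smooth compactly supported wave data we prove that this condition is necessary and sufficient for stability under small massive perturbations, the borderline case included.
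\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the system
\begin{equation}\label{sys}
\begin{aligned}
(\p_t^2-\Delta)u&=Q:=A^{\alpha\beta}\p_\alpha v\p_\beta v+Dv^2,\\
(\p_t^2-\Delta+1)v&=u\LL v,\qquad \LL:=B^{\alpha\beta}\p_\alpha\p_\beta+E,
\end{aligned}
\end{equation}
for real functions on $[0,\infty)\times\R^3$. The coefficients are real constants, $B$ is symmetric, and $B^{00}=0$ as in \cite{IP}.

Wang and LeFloch--Ma introduced \eqref{sys} as a model for the Einstein-Klein-Gordon equations and solved it for small compactly supported data (see \cite{LM1} and the account in \cite{IP}). Ionescu--Pausader \cite{IP} proved global regularity and modified scattering for small data with $70$ derivatives and three weights. Another proof for non-compact data is due to LeFloch--Ma \cite{LM2}. The asymptotics and the wave operators were studied by Chen--Lindblad \cite{CL} and Ouyang \cite{Ou}. Both components are small in all of these works.

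Every free wave $u_L$ gives an exact solution $(u_L,0)$ of \eqref{sys}, which plays the role of a vacuum space-time. It is natural to ask which of these solutions are stable. For several semilinear massive-massless systems one of the fields can be arbitrarily large; see Fang--Wang--Yang \cite{FWY} and Cai--Dong--Li--Zhao \cite{CDLZ}. On the other hand, Bigorgne \cite{Bi} found instabilities, driven by the linear transport, in Vlasov-wave systems without the null condition. We show that the quasilinear system \eqref{sys} has both stable and unstable large waves, and we locate the boundary between them exactly.

\subsection{The main theorems}
Let $r=|x|$, $\omega=x/r$, $q=r-t$, $\p=(\p_t,\nabla)$, and
\[
\Gamma_j:=x_j\p_t+t\p_j,\qquad \Lambda:=\la\nabla\ra,\qquad U:=(\p_t-i\Lambda)v.
\]
Let $u_L$ be the free wave with the same data $(u_0,\dot u_0)$ as $u$. We assume that $u_0\to0$ at infinity and that $g:=(\nabla u_0,\dot u_0)$ has finite, but not small, norm
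\[
\|g\|_{\mathcal X}:=\sum_{j=0}^3\|\la x\ra^{\min(j,2)+1/2}\nabla^jg\|_{L^2}.
\]
Define
\[
b(y):=B^{ij}y_iy_j-2B^{0j}y_j,\qquad G_t(q,\omega):=t\,b(\omega)\,u_L(t,(t+q)\omega).
\]
By Lemma \ref{free}, $\p_qG_t$ has a locally uniform limit $G'$ as $t\to\infty$. We use two conditions.
\begin{itemize}
\item[(H)] The matrix $\delta^{ij}+u_LB^{ij}+u_L^2B^{0i}B^{0j}$ is positive definite on $[0,\infty)\times\R^3$.
\item[(NT)] Each point $(q,\omega)$ at which $G'\le-1$ has a neighborhood on which $G_t\le-c$, for some $c>0$ and all large $t$.
\end{itemize}
Condition (H) only says that the equation for $v$ is hyperbolic on the background. For $C_c^\infty$ data, $G_t$ converges to a smooth function $G$, which is $b(\omega)$ times the radiation field of $u_L$. The non-trapping condition (NT) then reads
\begin{equation}\label{NT}
\p_qG>-1\quad\text{at every point where}\quad G\ge0.
\end{equation}

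\begin{theorem}\label{main}
Assume that $g\in\mathcal X$ and that {\rm(H)} and {\rm(NT)} hold. For every integer $k\ge40$ there is an integer $N>k$ with the following property. If $g\in H^N$ and $\overline\delta>0$, then there is $\overline\e>0$ such that all Klein-Gordon data with
\begin{equation}\label{data}
\|U(0)\|_{H^N}+\|\la x\ra U(0)\|_{H^1}\le\e_0\le\overline\e
\end{equation}
generate a unique global solution of \eqref{sys} with $\p u,U\in C([0,\infty);H^N)$. It satisfies
\begin{gather}
\|U(t)\|_{H^k}+\|\p^{\le1}\Gamma v(t)\|_{L^2}\lesssim\e_0\la t\ra^{\overline\delta},\qquad
\|\p^{\le2}v(t)\|_{L^4}\lesssim\e_0\la t\ra^{-3/4},\label{c1}\\
\|\p(u-u_L)(t)\|_{L^\infty}+\la t\ra^{-\overline\delta}\|(u-u_L)(t)\|_{L^\infty}\lesssim\e_0^2\la t\ra^{-1}.\label{c2}
\end{gather}
With $\ell=\sqrt{1-|y|^2}$ and $\Theta(t,y)=\frac{b(y)-E\ell^2}{2\ell}\int_0^tu(s,sy)\,ds$, there is a function $a$ such that
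\begin{equation}\label{c3}
t^{3/2}v(t,ty)-\operatorname{Re}\big[a(y)e^{-i(t\ell+\Theta(t,y))}\big]\to0\quad\text{in }L^2_{loc}(|y|<1).
\end{equation}
Finally, if $k$ is large enough in terms of a given integer $m\geq0$, then
\begin{equation}\label{c4}
\sup_{t\ge0}\|U(t)\|_{H^m}\lesssim\e_0.
\end{equation}
\end{theorem}

\begin{theorem}\label{unst}
Assume that $u_0,\dot u_0\in C_c^\infty$, that {\rm(H)} holds, and that \eqref{NT} fails. Then there are Klein-Gordon data in $C_c^\infty$ tending to $0$ in the Schwartz topology, times $t_n\to\infty$, and a constant $C$, such that the corresponding solutions $(u_n,v_n)$ exist on $[0,t_n]$ and, for every integer $k\geq0$,
\[
\sup_{t\le t_n}\|v_n(t)\|_{H^k}\gtrsim_k t_n^{k/2-C}.
\]
\end{theorem}

Call $(u_L,0)$ \emph{stable} if for every $m$ there are $N$ and $\overline\e$ such that \eqref{data} implies global existence and \eqref{c4}.

\begin{corollary}
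A free wave with $C_c^\infty$ data satisfying {\rm(H)} is stable if and only if \eqref{NT} holds.
\end{corollary}

\begin{remark}
(i) If $g$ is small in $\mathcal X\cap H^{43}$, then (H) and (NT) are automatic, and one can take $k=40$, $N=43$, with uniform constants. The hypothesis of \cite[Theorem 1.2]{IP} implies this smallness, by interpolation on dyadic annuli in Fourier space, and it implies \eqref{data}. Thus Theorem \ref{main} contains the global existence statement of \cite{IP}. Our Klein-Gordon data carry one weight instead of three, so we estimate one vector-field instead of three.

(ii) Consider the nonlinearity $u\Delta v$, for which $b=1$, and the wave $u_L=f(r-t-R)/r$ with $f\in C_c^\infty(0,\infty)$. Condition (H) holds for $R$ large. Every $f\le0$ gives a stable wave, whatever its size. A profile $f\ge0$ gives a stable wave exactly when $\min f'>-1$.

(iii) Theorem \ref{unst} does not assert blow-up. Whether small perturbations of an unstable wave remain global is left open.
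\end{remark}

\subsection{Overview of the proof}
The new part of the proof of Theorem \ref{main} is a pair of energy estimates. First, (NT) provides a weight for which the $H^N$ norm grows at most like $t^{\vartheta N/2+C}$, with $\vartheta<1$ and $C$ independent of $N$. Frequencies above $t^{1/2-}$ are therefore negligible. Second, at lower frequencies the mass term produced by a ghost weight, in the sense of Alinhac \cite{Al}, absorbs errors of size $t^{-1}|\p v|^2$ near the light cone, however large their coefficients are.

The nonlinear feedback is closed in $L^4$. As in \cite{IP}, this requires a decay estimate with no loss. We derive it from Klainerman's equation along rays \cite{Kl} by means of a truncated quartic energy. Pausader--Xie \cite{PX} combine one vector-field and a uniform $L^p$ bound in a similar way for the Hartree equation. The bound on $\p u$ uses an integration by parts on the backward cone, modeled on Glassey--Strauss \cite{GS}. Theorem \ref{unst} is proved with coherent states \cite{Ha,CR}.

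\subsection{The trapping mechanism}
The following heuristic explains \eqref{NT}. Near the cone, an outgoing massive particle of large momentum $\zeta$ has Hamiltonian $1/(2\zeta)+\zeta G/(2t)$ in the frame moving at speed $1$. In the variables $s=\log t$ and $\mu=t/\zeta^2$ its motion is autonomous:
\[
dq/ds=(G-\mu)/2,\qquad d\mu/ds=(1+\p_qG)\mu .
\]
This system has no equilibrium with $\mu\ge0$ and $\p_qG\le-1$ exactly when \eqref{NT} holds. At such an equilibrium the particle rides the wave, and its momentum grows at least like $t^{1/2}$. For linear microlocal analysis of massive fields near null infinity, see Sussman \cite{Su} and Molodyk--Vasy \cite{MV}.

\subsection{Organization}
Section \ref{s2} reduces global existence to a bootstrap proposition, and section \ref{s3} contains linear estimates. Section \ref{s4} draws the first consequences of the bootstrap assumption. Sharp decay and modified scattering are proved in section \ref{s5}, the energy estimates in section \ref{s6}, and Theorem \ref{unst} in section \ref{s7}.

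\section{Notation and the main proposition}\label{s2}

Let $\tu:=u-u_L$, $V:=e^{it\Lambda}U$, and $P_u:=\p_t^2-\Delta+1-u\LL$.

\subsection{Parameters}
For $\vartheta>0$ the set $\{G'\le-\vartheta\}$ is compact, by Lemma \ref{free}. By (NT) we can fix $\vartheta\in(0,1)$ such that this set has a neighborhood on which $G_t\le-c<0$ for large $t$. Choose $\beta\ge0$ in $C_c^\infty(\R\times\mathbb S^2)$, supported in that neighborhood and sufficiently large on $\{G'\le-\vartheta\}$. Since $|\p_qG_t|\lesssim\la q\ra^{-1}$, we have, uniformly in $(q,\omega)$,
\begin{equation}\label{beta}
\tfrac12\beta G_t-\p_qG_t\le\vartheta+o(1)\qquad\text{as }t\to\infty.
\end{equation}
Let $C_0:=C_*\sup_{t\ge1}t\|\p u_L(t)\|_{L^\infty}$, where $C_*=C_*(B,E)$ is the constant in \eqref{id} below. Fix $N$ such that
\[
N\vartheta+C_0+2<N-k,\qquad\text{and set}\qquad H(N):=(N\vartheta+C_0)/2+1.
\]
For small $g$ we can take $\vartheta=1/100$, $\beta=0$, $k=40$, $N=43$, and then \eqref{beta} holds without the $o(1)$. Next fix $\sigma\in(0,1/10]$ with
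\begin{equation}\label{sigma}
(1/2-2\sigma)(N-k)\ge H(N).
\end{equation}
Let $\eta>0$ be a small absolute constant, and let
\[
\delta:=\min(\sigma,\eta,\overline\delta)/20,\qquad H(0):=\delta,\qquad H(k):=2\delta.
\]
Implicit constants may depend on these parameters, on $u_L$, and on the coefficients. We write $t_*$ for a large time with the same dependence.

\subsection{The main bootstrap proposition}
Define
\[
\mathcal M(t):=\sum_{n\in\{0,k,N\}}\la t\ra^{-H(n)}\|U\|_{H^n}+\la t\ra^{-3\delta}\|\p^{\le1}\Gamma v\|_{L^2}+\la t\ra^{-4\delta}\|\la x\ra V\|_{H^1}.
\]

\begin{proposition}\label{boot}
Suppose that $(u,v)$ solves \eqref{sys} on $[0,T]$ and that
\begin{equation}\label{BA}
\mathcal M(t)\le\e_1\quad\text{on }[0,T],
\end{equation}
with $\e_1$ sufficiently small. Then, for $t_*\le T_0\le t\le T$,
\[
\mathcal M(t)\lesssim\mathcal M(T_0)+\e_1T_0^{-\delta/(2N)}+\e_1^2,
\]
with a constant independent of $T_0$, $T$ and $\e_1$.
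\end{proposition}

This implies global existence. Fix $T_0$ so large that the second term contributes at most $\e_1/4$. By (H) and the decay of $u_L$, the operator $P_{u_L}$ is uniformly hyperbolic. Standard local theory and Cauchy stability therefore give, for small $\e_0$, a solution on $[0,T_0]$ with $\mathcal M\le C(T_0)\e_0$. Here the weighted norms are propagated by the energy estimate for $\la x\ra\nabla^{\le1}v$, and they are continuous in time. Take $\e_1$ to be a sufficiently large multiple of $\e_0$, and then take $\overline\e$ small. Hyperbolicity persists by \eqref{u1} below, so a continuity argument gives a global solution satisfying \eqref{BA}.

The bounds \eqref{c1}--\eqref{c2} then follow from Lemma \ref{ubounds} and Proposition \ref{sharp}. We prove \eqref{c3} and \eqref{c4} at the ends of sections \ref{s5} and \ref{s6}.

\section{Some lemmas}\label{s3}

We use the classical estimates of Strichartz \cite{St1,St2},
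\begin{equation}\label{Str}
\big\||\nabla|^{-1}\sin(t|\nabla|)f\big\|_{L^4}\lesssim t^{-1/2}\|f\|_{L^{4/3}},\qquad
\|e^{it|\nabla|}f\|_{L^4_{t,x}}\lesssim\|f\|_{\dot H^{1/2}}.
\end{equation}
For $i+j=n$, the Gagliardo--Nirenberg and H\"older inequalities give
\begin{equation}\label{GN}
\begin{aligned}
\|\nabla^if\,\nabla^jh\|_{L^2}&\lesssim\|f\|_{L^\infty}\|\nabla^nh\|_{L^2}+\|\nabla^nf\|_{L^4}\|h\|_{L^4},\\
\|\nabla^if\,\nabla^jf\|_{L^{4/3}}&\lesssim\|f\|_{L^4}\|\nabla^nf\|_{L^2}.
\end{aligned}
\end{equation}
For every sphere $\Sigma\subset\R^3$, integration along the outward normals gives
\begin{equation}\label{tr}
\int_\Sigma|f|\le\|\nabla f\|_{L^1},\qquad f\in W^{1,1}(\R^3).
\end{equation}
Finally let $y=x/t$, $\widehat y=(1,-y)$ and $\ell^2=1-|y|^2$. Since $\p_j=t^{-1}\Gamma_j-y_j\p_t$,
\begin{equation}\label{alg}
\p_\alpha\p_\beta\phi=\widehat y_\alpha\widehat y_\beta\,\p_t^2\phi+O(t^{-1}|\p\Gamma^{\le1}\phi|)\qquad\text{for }r\le t.
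\end{equation}

\begin{lemma}\label{free}
For $t\ge1$,
\[
|u_L|+|\Gamma u_L|\lesssim t^{-1}\log(2t)\|g\|_{\mathcal X},\qquad
|\p u_L|+|\nabla^2u_L|\lesssim t^{-1}\la q\ra^{-1}\|g\|_{\mathcal X},
\]
with absolute constants. Moreover $\p_qG_t$ converges locally uniformly as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\|g\|_{\mathcal X}=1$ and $\Sigma=\p B(x,t)$. By Kirchhoff's formula, a free wave with data $(f_0,f_1)$ is bounded at $(t,x)$ by
\[
Ct^{-1}\int_\Sigma(|\nabla f_0|+|f_1|)+Ct^{-2}\int_\Sigma|f_0|.
\]
The sphere meets $O(\log 2t)$ dyadic shells $\la x'\ra\approx R$, all with $R\gtrsim\la q\ra$. Apply \eqref{tr} with a cutoff, and then the Cauchy--Schwarz inequality. This shows that the integral of $|g|+R|\nabla g|+R|\nabla^2g|$ over the part of $\Sigma$ in each shell is $O(1)$. By Sobolev embedding on the shells, $|g|\lesssim\la x'\ra^{-2}$, and so $|u_0|\lesssim\la x'\ra^{-1}$. The mean of $|x'|^{-1}$ over $\Sigma$ is at most $1/t$. These facts give all the bounds, since $\Gamma_ju_L$ has data $(x_j\dot u_0,\,x_j\Delta u_0+\p_ju_0)$.

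For $C_c^\infty$ data, $tu_L$ is a smooth function of $(1/t,q,\omega)$ up to $1/t=0$, for bounded $q$ \cite[Section 6.2]{Ho}. By Hardy's inequality such data are dense in $\mathcal X$. The convergence for general data now follows from the bound on $\p u_L$.
\end{proof}

\begin{lemma}\label{lin}
Let $\lambda,t\ge1$, let $\widehat f$ be supported in $\{|\xi|\le\lambda\}$, and let $\psi=e^{-it\Lambda}f$. Then, for $2\le p<6$, $a=3(1/2-1/p)$, and every sphere $\Sigma$,
\begin{align}
\|\psi\|_{L^p}&\lesssim t^{-a}\lambda^{5a/3}\|f\|_{L^2}^{1-a}\|\la x\ra f\|_{L^2}^a,\label{l1}\\
\|\psi\|_{L^2(r\ge t-t\lambda^{-2}/40)}&\lesssim t^{-1}\lambda^4\|\la x\ra f\|_{L^2},\label{l2}\\
\|\psi\|_{L^2(\Sigma)}^2&\lesssim t^{-1}\lambda^5\|f\|_{L^2}\|\la x\ra f\|_{L^2}.\label{l3}
\end{align}
\end{lemma}

\begin{proof}
At frequencies $\lesssim\lambda$ the propagator has $L^1\to L^\infty$ norm $O(\lambda^{5/2}t^{-3/2})$. Interpolation and the inequality $\|f\|_{L^{p'}}\lesssim\|f\|_{L^2}^{1-a}\|xf\|_{L^2}^a$ give \eqref{l1}.

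Next, $x\psi=e^{-it\Lambda}(xf)+t\,\mathfrak m(-i\nabla)\psi$, where $\mathfrak m$ is $\xi/\la\xi\ra$ cut off smoothly to $|\xi|\le2\lambda$. We have $|\mathfrak m|\le1-\lambda^{-2}/10$. Also $\|x\mathcal F^{-1}\mathfrak m\|_{L^1}\lesssim1$, because $\nabla\mathfrak m$ is a symbol of order $-1$ uniformly in $\lambda$. Let $\chi$ equal $1$ on the region in \eqref{l2} and vanish for $r\le t-t\lambda^{-2}/20$, with $|\nabla\chi|\lesssim\lambda^2/t$. Commuting $\chi$ with the multiplier, we get
\[
t(1-\lambda^{-2}/20)\|\chi\psi\|_{L^2}\le\|xf\|_{L^2}+t(1-\lambda^{-2}/10)\|\chi\psi\|_{L^2}+C\lambda^2\|f\|_{L^2}.
\]
This proves \eqref{l2}.

For \eqref{l3} apply \eqref{tr} to $\fe=|\psi|^2+\max(\ell^2,0)|\psi_t|^2$. For $r\le t$, \eqref{alg} gives $\psi+\ell^2\psi_{tt}=O(t^{-1}|\p\Gamma^{\le1}\psi|)$. Therefore
\[
|\nabla\fe|\le t^{-1}|\Gamma\fe|+|\p_t\fe|\lesssim t^{-1}|\p^{\le1}\psi||\p^{\le1}\Gamma^{\le1}\psi|.
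\]
By conservation of energy, the last two factors have $L^2$ norms $O(\lambda\|f\|_{L^2})$ and $O(\lambda^2\|\la x\ra f\|_{L^2})$. For $r\ge t$ use $|\nabla\fe|\le2|\psi||\nabla\psi|$ and \eqref{l2}.
\end{proof}

\section{Consequences of the bootstrap assumption}\label{s4}

In sections \ref{s4}--\ref{s6} we assume \eqref{BA}.

\subsection{The Klein-Gordon component}
Let
\[
\bv:=\nabla^{\le1}\p^{\le1}v,\qquad\bw:=\la x/t\ra^{-1}\p^{\le1}\Gamma^{\le1}v,\qquad\OO_t:=\{r\ge t-4t^{1-2\eta}\}.
\]

\begin{lemma}\label{vbounds}
For every sphere $\Sigma$,
\begin{gather}
\la t\ra^{3/4}\|\bv\|_{W^{1,4}}+\la t\ra^{9/10}\|\bv\|_{L^5}+\la t\ra^{1/2}\|\bv\|_{L^2(\Sigma)}+\|(r-t)_+\bv\|_{L^2}\lesssim\e_1\la t\ra^{4\delta},\label{v1}\\
\la t\ra^{3/4}\|\bv\|_{L^4(\OO_t)}+\la t\ra^{1/2}\|\bv\|_{L^2(\Sigma\cap\OO_t)}\lesssim\e_1\la t\ra^{-4\eta},\label{v2}\\
\|\bv\|_{L^2(\Sigma)}^2\lesssim\e_1^2R^{-3/2}\la t\ra^{8\delta}\quad\text{if }\Sigma\subset\{r\ge t+R\},\ R\ge2,\label{v3}\\
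\|\bw\|_{H^1}\lesssim\e_1t^{1/12}\quad\text{if }t\ge1.\label{v4}
\end{gather}
\end{lemma}

\begin{proof}
At a fixed time $t$, $v$ has the same Cauchy data as the free Klein-Gordon solution with initial data $(-\Lambda^{-1}\operatorname{Im}V(t),\operatorname{Re}V(t))$. The energy of a free solution with weight $(r-t)_+^2$ does not increase. This bounds the last term in \eqref{v1}. If $\chi$ is a cutoff to $\{r\ge t+R/2\}$, it follows that $\|\chi\bv\|_{L^2}\lesssim\e_1R^{-1}\la t\ra^{4\delta}$. Interpolation with $H^2$ and \eqref{tr} give \eqref{v3}.

For the remaining bounds we may assume $t\ge1$. The piece of $\bv$ at dyadic frequency $\lambda\geq1$ is a sum of terms $e^{-it\Lambda}f$ and their conjugates, with
\[
\lambda^{39}\|f\|_{L^2}+\|\la x\ra f\|_{L^2}\lesssim\e_1t^{4\delta}.
\]
By Lemma \ref{lin}, its norms in $L^4$, $L^5$ and $L^2(\Sigma)$ are at most $C\e_1t^{4\delta}$ times
\[
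t^{-3/4}\lambda^{-8},\qquad t^{-9/10}\lambda^{-2},\qquad t^{-1/2}\lambda^{-17}.
\]
This proves \eqref{v1}, and also \eqref{v2} for the pieces with $\lambda\ge ct^\eta$. If $\lambda\le ct^\eta$ with $c$ small, then \eqref{l2} bounds the $H^1$ norm of the piece on a unit neighborhood of $\OO_t$ by $C\e_1\lambda^5t^{-1+4\delta}$. This completes the proof of \eqref{v2}.

The energy inequality for $\tu$ gives the crude bound
\begin{equation}\label{crude}
\|u\|_{L^\infty}+\|\nabla u\|_{H^k}\lesssim t^{1+4\delta}.
\end{equation}
Using the equation for $\p_t^2v$, we deduce $\|\bw\|_{H^{39}}\lesssim\e_1t^3$. Interpolation with $\|\bw\|_{L^2}\lesssim\e_1t^{3\delta}$ gives \eqref{v4}.
\end{proof}

\subsection{The wave component}

\begin{lemma}\label{ubounds}
We have
\begin{gather}
|\tu|\lesssim\e_1^2\la t\ra^{-1+9\delta},\qquad|\p\tu|\lesssim\e_1^2\la t\ra^{-1},\label{u1}\\
|\tu|\lesssim_R\e_1^2\la t\ra^{-1}\quad\text{if }t-r\le R,\label{u2}\\
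|\p u|\lesssim t^{-7/6}\quad\text{if }t-r\ge t^{1-2\eta}/2\text{ and }t\ge t_*.\label{u3}
\end{gather}
\end{lemma}

\begin{proof}
We may assume $t\ge1$. Fix $(t,x)$, and let $d=t-|x|$ and $\Sigma_s=\p B(x,t-s)$. Put
\[
I[f]:=\int_0^t\frac{ds}{4\pi(t-s)}\int_{\Sigma_s}f(s),\qquad M(s):=\e_1^{-2}\int_{\Sigma_s}|\bv(s)|^2.
\]
Then $\tu=I[Q]$ and $\p\tu=I[\p Q]+O(\e_1^2M(0)/t)$. By \eqref{v1}, and by \eqref{tr} applied to $|\bv|^4$,
\begin{equation}\label{M}
M(s)\lesssim\min\big(\la s\ra^{-1+8\delta},\,(t-s)\la s\ra^{-3/2+8\delta}\big).
\end{equation}
The first bound in \eqref{u1} follows. In particular $u$ is bounded, so $|Q|+|\p Q|\lesssim|\bv|^2$.

Points $x'\in\Sigma_s$ satisfy $|x'|\ge|s-d|$. If $d\le R$, then $\Sigma_s\subset\OO_s$ for $s\ge C(R)$. Thus \eqref{v2} and \eqref{M} give $|\tu|+|\p\tu|\lesssim_R\e_1^2/t$.

Assume now $d\ge16$. Three ranges of $s$ can be estimated directly.
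\begin{itemize}
\item By \eqref{v3}, the range $s\le d/4$ and the term $M(0)/t$ contribute $O(\e_1^2t^{-1}d^{-1/5})$.
\item By \eqref{M}, the range $t-s\le2t^{1/4}$ contributes $O(\e_1^2t^{-6/5})$.
\item For $s\ge d^{1+3\eta}$ we have $\Sigma_s\subset\OO_s$, so this range contributes $O(\e_1^2/t)$. It is empty under the assumptions of \eqref{u3}.
\end{itemize}
In view of Lemma \ref{free}, it remains to show that $|I[\chi\p Q]|\lesssim\e_1^2t^{-1}d^{-1/5}$. Here $\chi(s)$ is a cutoff supported in $\{d/8\le s\le2d^{1+3\eta},\ t-s\ge t^{1/4}\}$, with $|\chi'|\lesssim t/(s(t-s))$.

Parametrize the cone by $x'$, so that $s=t-|x'-x|$. Let $\nu=(x'-x)/|x'-x|$, $\widetilde Q(x')=Q(s,x')$, and $z=x'+s\nu=x+t\nu$. On the cone,
\[
\nabla Q=\nabla\widetilde Q+\nu\,\p_sQ,\qquad\p_sQ=|z|^{-2}z\cdot(\Gamma Q-s\nabla\widetilde Q).
\]
We have $|z|\ge\max(d,|x'|-s)\gtrsim d\la x'/s\ra$ and $s/|z|\lesssim d^{3\eta}$. Also $|\nabla z|=t|\nabla\nu|\lesssim t/(t-s)$. Integrating $\nabla\widetilde Q$ by parts in $x'$, we obtain
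\[
|I[\chi\p Q]|\lesssim\int_{\operatorname{supp}\chi}\Big[\frac{\|\bv\|_{L^2(\Sigma_s)}\|\bw\|_{L^2(\Sigma_s)}}{d\,(t-s)}+\e_1^2d^{6\eta}\frac{t\,M(s)}{s(t-s)^2}\Big]ds.
\]
By \eqref{v1} and \eqref{v4}, the first numerator is $O(\e_1^2s^{-5/12+4\delta})$. The first term therefore contributes $O(\e_1^2t^{-1}d^{-1/3})$. By \eqref{M}, the second contributes $O(\e_1^2t^{-1}d^{6\eta}(d^{-1+8\delta}+t^{-1/4+8\delta}))$. Since $d\le t$, the claim follows.
\end{proof}

\section{Sharp decay and modified scattering}\label{s5}

\begin{proposition}\label{sharp}
We have $\|\p^{\le2}v(t)\|_{L^4}\lesssim\e_1\la t\ra^{-3/4}$ on $[0,T]$.
\end{proposition}

\begin{proof}
Only the equation $P_uv=0$ and the bounds above are used, so we may divide $v$ by $\e_1$. We write $t^{a+}$ for $t^{a+C\eta}$ with $C$ an absolute constant. By \eqref{v1} we may assume $t\ge t_*$. By \eqref{v2} it suffices to estimate $v$ where $r<t$ and $\ell\ge2t^{-\eta}$. We work in the larger region $\ell\ge t^{-\eta}$, where \eqref{u3} applies.

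{\bf Step 1.} The equation and \eqref{alg} give
\begin{equation}\label{vtt}
\p_t^2v=-\ell^{-2}v+O(t^{-1+}|\bw|),\qquad u\LL v=u(E-b(y)\ell^{-2})v+O(t^{-2+}|\bw|).
\end{equation}
Let $S=\p_t+y\cdot\nabla$ be the time derivative at fixed $y$. With $\Omega_{ij}=x_i\p_j-x_j\p_i=y_i\Gamma_j-y_j\Gamma_i$, we have
\[
\ell^2(\p_t^2-\Delta)=S^2+3t^{-1}S-t^{-2}\Delta_H,\qquad\Delta_H=\sum_j\Gamma_j^2-\sum_{i<j}\Omega_{ij}^2.
\]
Hence $\psi=t^{3/2}v$ satisfies
\begin{equation}\label{ode}
S^2\psi+\mathfrak m^2\psi=t^{-1/2}\Delta_Hv+O(t^{-1/2+}|\bw|),\qquad\mathfrak m^2:=\ell^2+(b(y)-E\ell^2)u.
\end{equation}
Here $\mathfrak m\approx\ell$, $|S\mathfrak m^2|\lesssim t^{-7/6}$ and $|\Gamma\mathfrak m^2|\lesssim1$. The fields $\Gamma_j$ and $\Omega_{ij}$ are divergence free in space-time. So, for $f$ supported in $\{r<t\}$,
\begin{equation}\label{ibp}
\Big|\int_{t_1}^{t_2}\!\!\int f\Delta_Hv\,dxdt\Big|\lesssim\int_{t_1}^{t_2}\!\!\int|\Gamma f||\bw|\,dxdt+\sum_{i=1,2}t_i\int|f||\bw|(t_i)\,dx.
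\end{equation}

{\bf Step 2.} Let $K=t^{1/2}$ and
\[
\fe:=\ell^{-6}\big[(S\psi)^2+\mathfrak m^2\psi^2\big],\qquad\Phi(t,\fe):=\frac{\fe^2}{1+\fe/K}.
\]
With primes denoting derivatives in $\fe$,
\[
|\Phi'|+\fe|\Phi''|+t|\p_t\Phi'|\lesssim\min(\fe,K),\qquad t|\p_t\Phi|+|\fe^2-\Phi|\lesssim K^{-1/2}\fe^{5/2}.
\]
Let $\chi$ be a smooth function of $t^\eta\ell$, equal to $0$ for $t^\eta\ell\le1$ and to $1$ for $t^\eta\ell\ge2$. We have $\fe^{1/2}\lesssim t^{3/2+3\eta}|\bv|$ and $dy=t^{-3}dx$. Thus \eqref{v1} and \eqref{v2} give
\begin{equation}\label{eb}
\int\chi(\fe^2+\fe^{5/2})\,dy\lesssim t^{0+},\qquad\int|S\chi|\fe^2\,dy\lesssim t^{-1-4\eta}.
\end{equation}
Now differentiate $J(t):=\int\chi\Phi\,dy$. By \eqref{ode},
\[
S\fe=2\ell^{-6}t^{-1/2}S\psi\,\Delta_Hv+O\big(t^{1+}|\bw|^2+t^{-7/6+}\fe\big).
\]
Using \eqref{eb} and $\|\bw\|_{L^2}\lesssim t^{0+}$, we find
\[
J'(t)=\int f\Delta_Hv\,dx+O\big(t^{-1-4\eta}+t^{-5/4+}+Kt^{-2+}+t^{-7/6+}\big),
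\]
where $f=2\chi\Phi'\ell^{-6}t^{-7/2}S\psi$. Since $|\Gamma\fe|\lesssim t^{3/2+}\fe^{1/2}|\bw|$ and $|S\psi|\le\fe^{1/2}$, we have $|f|+|\Gamma f|\lesssim Kt^{-2+}|\bw|$. By \eqref{ibp}, $J$ is bounded. Therefore
\[
\int\chi\fe^2\,dy\lesssim J+K^{-1/2}t^{0+}\lesssim1.
\]

{\bf Step 3.} The identity $\ell^2\p_tv=Sv-t^{-1}y\cdot\Gamma v$, together with \eqref{alg} and \eqref{vtt}, shows that
\[
|\p^{\le2}v|\lesssim t^{-3/2}\fe^{1/2}+t^{-1+}|\bw|.
\]
The proposition follows from Step 2 and \eqref{v4}.
\end{proof}

\begin{proof}[Proof of \eqref{c3}]
Restrict $y$ to a compact subset of the unit ball, and let $W=e^{i(t\ell+\Theta)}(S\psi-i\mathfrak m\psi)$. Since $\mathfrak m=\ell+S\Theta+O(u^2)$, \eqref{ode} gives
\[
SW=e^{i(t\ell+\Theta)}t^{-1/2}\Delta_Hv+O(t^{1/3}|\bw|).
\]
We have $\Gamma_j=y_jtS+(\delta_{jl}-y_jy_l)\p_{y_l}$. Thus $\Gamma(t\ell)=0$, and $|\Gamma\Theta|\lesssim t^{5/6}$ by \eqref{u3}. Also $|\Delta_Hv|\lesssim t|\bw|$. Hence $\Gamma W$ and $tSW$, and therefore $\nabla_yW$, are $O(t^{5/6+})$ in $L^2_y$, while $W$ is $O(t^{0+})$.

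Let $t_1\le t_2\le2t_1$ and let $\chi(y)$ be a cutoff. Integrate $\frac d{dt}\int\chi|W(t)-W(t_1)|^2dy$ over $[t_1,t_2]$ and use \eqref{ibp}. This yields $\int\chi|W(t_2)-W(t_1)|^2dy\lesssim t_1^{-1/6+}$. Summing dyadically, we see that $W$ converges in $L^2_{loc}$, which gives \eqref{c3}.
\end{proof}

\section{Energy estimates}\label{s6}

We prove Proposition \ref{boot}. Throughout this section $t\ge t_*$, so $u$ is small.

\subsection{The commuted equations}
Let $\phi$ be either the full tensor $\nabla^nv$, with $n\in\{0,k,N\}$, or $\Gamma v$. Set $H=H(n)$ in the first case and $H=3\delta$ in the second. Write $P_u\phi=F_0+F$, where $F_0=0$ for $\phi=v$ and $\phi=\Gamma v$, and otherwise
\[
(F_0)_{i_1\dots i_n}=\sum_{l=1}^n\p_{i_l}u_L\;B^{\alpha\beta}\p_\alpha\p_\beta\Big(\prod_{l'\ne l}\p_{i_{l'}}\Big)v .
\]
Note that $|F_0|\lesssim|\p u_L||\p\phi|$.

\begin{lemma}
There is a function $\varkappa$ with $\|\varkappa\|_{L^4(dt)}\lesssim1$ such that
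\begin{equation}\label{F}
\|F\|_{L^2}\lesssim\e_1t^{H-1}(t^{-\delta/N}+\e_1^2)+\e_1t^{-3/4}\varkappa(t).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Str}, \eqref{GN} and Proposition \ref{sharp},
\begin{equation}\label{u4}
\|\nabla^n\tu\|_{L^4}\lesssim\e_1^2\int_0^t(t-s)^{-1/2}\la s\ra^{H(n)-3/4}ds\lesssim\e_1^2t^{H(n)-1/4}.
\end{equation}
In the same way $\|\Gamma\tu\|_{L^4}\lesssim\e_1^2t^{3\delta-1/4}$, since $\Gamma\tu$ has source $\Gamma Q$ and data $(0,xQ(0))$.

For $\phi=v$ we have $F=0$. For $n\in\{k,N\}$ expand $[\nabla^n,u]\LL v$, and apply \eqref{GN} with $f=\nabla^2u_L$ and with $f=\nabla\tu$. This gives
\[
\|F\|_{L^2}\lesssim t^{-1}\|U\|_{H^{n-1}}+\|\nabla\tu\|_{L^\infty}\|U\|_{H^n}+\big(\|\nabla^nu_L\|_{L^4}+\|\nabla^n\tu\|_{L^4}\big)\|\LL v\|_{L^4}.
\]
Interpolation with $L^2$ gives $\|U\|_{H^{n-1}}\lesssim\e_1t^{H(n)-\delta/N}$. We take $\varkappa=\|\nabla^nu_L\|_{L^4}$ and use \eqref{Str}.

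For $\phi=\Gamma v$ we have $|F|\lesssim(|u|+|\Gamma u|)|\p^{\le2}v|$. The part involving $u_L$ is estimated in $L^\infty\times L^2$, and the part involving $\tu$ in $L^4\times L^4$.
\end{proof}

\subsection{The weighted identity}
Let $\gd_j=\p_j+\omega_j\p_t$ and
\begin{align*}
e&=\tfrac12\big(|\p\phi|^2+uB^{ij}\p_i\phi\cdot\p_j\phi+(1-Eu)|\phi|^2\big),\\
f^j&=\phi_t\cdot\p_j\phi+uB^{ij}\phi_t\cdot\p_i\phi+uB^{0j}|\phi_t|^2.
\end{align*}
Direct calculation gives
\begin{equation}\label{id}
|\p_te-\p_jf^j-\phi_t\cdot P_u\phi|\le C_*|\p u|\,e
\end{equation}
and
\[
e+\omega_jf^j=\tfrac12\big(|\gd\phi|^2+uB^{ij}\gd_i\phi\cdot\gd_j\phi+(1-Eu)|\phi|^2\big)-\tfrac12u\,b(\omega)|\phi_t|^2.
\]
Let $w(t,q,\omega)$ be bounded, with $\p_qw\ge0$. Put $W=\exp w$ and $\EE=\int We\,dx\approx\|\p^{\le1}\phi\|_{L^2}^2$. Then
\begin{equation}\label{en}
\begin{aligned}
\EE'+\frac14\int W\p_qw\,(|\gd\phi|^2+|\phi|^2)\le\int W\Big[&\phi_t\cdot(F_0+F)+\tfrac12\p_qw\,u\,b\,|\phi_t|^2+(C_*|\p u|+\p_tw)e\\
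&+Cr^{-1}|\nabla_\omega w|\big(|\gd\phi|e^{1/2}+|u|e\big)\Big].
\end{aligned}
\end{equation}
Fix a smooth bounded nondecreasing function $h$, with $h'\ge1$ on $[-2,2]$ and $h'=0$ outside $[-3,3]$. Set $w_0=t^{-\sigma}h(q/t^\sigma)$. Then $\p_qw_0\ge t^{-2\sigma}$ for $|q|\le2t^\sigma$. The quantities $\p_tw_0$ and $u\,\p_qw_0$ are $O(t^{-1-\sigma})$, and so is $\p u_L$ for $|q|\ge t^\sigma$.

\subsection{The top order}
Let $\phi=\nabla^Nv$. Take $w=w_0+Nw_1$, where
\[
w_1=\big(1-\chi(q/t^\sigma)\big)\int_{-\infty}^q\beta(q',\omega)\,dq'+\chi(q/t^\sigma)\max_{\omega'}\int_\R\beta(q',\omega')\,dq',
\]
and $\chi$ increases from $0$ to $1$ on $[1/2,1]$. For large $t$ we have $0\le\p_qw_1=\beta+O(t^{-\sigma})$ and $\p_tw_1\le0$. Also $\nabla_\omega w_1$ is bounded and supported in $\{|q|\le t^\sigma\}$. By \eqref{u1} and \eqref{u2},
\begin{equation}\label{t1}
\tfrac12\p_qw\,u\,b=\frac N{2t}\beta G_t+O(\e_1^2t^{-1}+t^{-1-\sigma/2}).
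\end{equation}

We need the exact coefficient of the main part of $\phi_t\cdot F_0$. Let $\Psi=\nabla^{N-1}v$ and $\Pi=\omega_j\p_t\p_j\Psi$. Then
\[
\p_i\p_j\Psi=-\omega_i\p_t\p_j\Psi+O(|\gd\phi|).
\]
The left side is symmetric in $i,j$. It follows that $\p_t\p_j\Psi=\omega_j\Pi+O(|\gd\phi|)$, and hence $B^{\alpha\beta}\p_\alpha\p_\beta\Psi=-b\,\Pi+O(|\gd\phi|)$. Thus
\begin{equation}\label{t2}
\phi_t\cdot F_0=N\p_iu_L\,\p_t\p_i\Psi\cdot B^{\alpha\beta}\p_\alpha\p_\beta\Psi=-\frac Nt\p_qG_t\,|\phi_t|^2+O(|\p u_L||\gd\phi|e^{1/2}).
\end{equation}
Moreover $|\phi_t|^2\le(1+o(1))e+C|\gd\phi|e^{1/2}$. By \eqref{beta}, \eqref{t1} and \eqref{t2}, the bracket in \eqref{en} is therefore at most
\[
\frac{N\vartheta+C_0+o(1)+C\e_1^2}{t}\,e+\frac Ct\mathbf 1_{\{|q|\le t^\sigma\}}|\gd\phi|e^{1/2}+|\phi_t||F|.
\]
The middle term is absorbed by the left side of \eqref{en}, at the cost of $Ct^{-2+2\sigma}e$. For $t_*$ large and $\e_1$ small we conclude that
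\[
\EE'\le(2H-1)t^{-1}\EE+C\|F\|_{L^2}\EE^{1/2}.
\]
Gronwall's inequality and \eqref{F} now give
\begin{equation}\label{imp}
t^{-H}\|\p^{\le1}\phi(t)\|_{L^2}\lesssim\mathcal M(T_0)+\e_1T_0^{-\delta/(2N)}+\e_1^2.
\end{equation}

\subsection{The lower orders}
Let $\phi\in\{v,\nabla^kv,\Gamma v\}$ and $w=w_0$. We have $|\phi_t|\le|\gd\phi|+|\nabla\phi|$. After absorbing the terms $t^{-1}(|\gd\phi|^2+|\phi|^2)$, we get from \eqref{en}
\begin{equation}\label{low}
\EE'+ct^{-2\sigma}\!\int_{|q|\le2t^\sigma}\!|\phi|^2\le\frac Ct\int_{|q|\le t^\sigma}\!|\nabla\phi|^2+C\Big(\frac1{t^{1+\sigma}}+\frac{\e_1^2}t\Big)\EE+C\|F\|_{L^2}\EE^{1/2}.
\end{equation}
Let $\lambda=t^{1/2-2\sigma}$. Interpolation on unit cubes gives, for $j\ge1$,
\[
\int_{|q|\le t^\sigma}|\nabla\phi|^2\lesssim\lambda^2\int_{|q|\le2t^\sigma}|\phi|^2+\lambda^{-2j}\int_{r\le2t}|\nabla^{j+1}\phi|^2.
\]
The first term is absorbed in \eqref{low}, because $t^{-1}\lambda^2=t^{-4\sigma}$. The second is $O(\e_1^2)$ for a suitable $j$. For $\phi=v$ or $\nabla^kv$, take $j=N-k$ and use \eqref{sigma}. For $\phi=\Gamma v$, take $j=10$ and use $\|\nabla^{11}\Gamma v\|_{L^2(r\le2t)}\lesssim\e_1t^{1+2\delta}$.

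Now insert $\EE\lesssim\e_1^2t^{2H}$ and \eqref{F} in \eqref{low}, and integrate. We obtain
\[
\EE(t)\le\EE(T_0)+C\e_1^2t^{2H}(t^{-\delta/N}+\e_1^2).
\]
So \eqref{imp} holds in these cases too.

\subsection{The profile}
As in \cite[Lemma 6.1]{IP}, the equation $(\p_t+i\Lambda)U=u\LL v$ gives
\[
\Gamma_jU=x_ju\LL v-ie^{-it\Lambda}x_j\Lambda V.
\]
The commutator $[\Gamma_j,\p_t-i\Lambda]v$ is bounded in $L^2$ by $C\|U\|_{L^2}$. Therefore
\[
\|\la x\ra V\|_{H^1}\lesssim\|\p^{\le1}\Gamma v\|_{L^2}+\|U\|_{H^1}+t\|u\LL v\|_{L^2}+\|u\|_{L^\infty}\|(r-t)_+\bv\|_{L^2}\lesssim\e_1t^{3\delta}.
\]
Here we used Lemma \ref{free}, \eqref{v1}, \eqref{u1}, \eqref{u4} and Proposition \ref{sharp}. The last term of $\mathcal M(t)$ is thus $O(\e_1T_0^{-\delta})$. Together with \eqref{imp}, this proves Proposition \ref{boot}.

\subsection{Proof of \eqref{c4}}
Let $k$ be large in terms of $m$. Interpolate the pointwise bounds on $\nabla u$ with \eqref{crude}, on unit balls. This shows that
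\[
\mathfrak d:=|\p u|+\sum_{1\le j\le m}|\nabla^ju|
\]
is $O(t^{-1+\eta})$ everywhere and $O(t^{-1-\eta})$ outside $\OO_t$. Next, apply \eqref{l2} to the frequencies below $ct^{\min(\eta,1/(2m+8))}$, and the $H^k$ bound to the others. This gives $\|\nabla^{\le m}\p^{\le1}v\|_{L^2(\OO_t)}\lesssim\e_1t^{-\eta}$. By \eqref{id}, the unweighted energy of $\nabla^{\le m}v$ has derivative at most
\[
C\int\mathfrak d\,|\nabla^{\le m}\p^{\le1}v|^2dx\lesssim\e_1^2t^{-1-\eta/2}.
\]
This is integrable, and the proof of Theorem \ref{main} is complete. \qed

\section{Instability}\label{s7}

We prove Theorem \ref{unst}. The data are now in $C_c^\infty$, so $|\p^\alpha u_L|\lesssim\la t\ra^{-1}$ for all $\alpha$. By (H) and the energy inequality, solutions of $P_{u_L}\phi=0$ satisfy
\begin{equation}\label{poly}
\|\p^{\le1}\phi(t)\|_{H^n}\lesssim_n\Big(\frac{\la t\ra}{\la t'\ra}+\frac{\la t'\ra}{\la t\ra}\Big)^{C(n)}\|\p^{\le1}\phi(t')\|_{H^n}.
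\end{equation}

\subsection{The classical flow}
The function $G$ has compact support in $q$. Fix $\omega_*$ for which the set $\{q:G\ge0,\ \p_qG\le-1\}$ is nonempty, and let $q_*$ be its largest element. At $(q_*,\omega_*)$ we have
\begin{equation}\label{alt}
\text{either}\quad G=0,\ \p_qG\le-1,\qquad\text{or}\quad G>0,\ \p_qG=-1,\ \p_q^2G\ge0.
\end{equation}
Use the coordinates $X=(s,q,\theta)\in\R^4$, where $s=\log t$ and $\theta$ is a chart near $\omega_*$. We restrict $(q,\theta)$ to a bounded neighborhood $\mathcal U$ of $(q_*,\theta_*)$ and take $s$ large. Denote the dual variables by $\Xi=(\tau,\zeta,\kappa)$.

In these coordinates $\p_t=t^{-1}\p_s-\p_q$, and $tu_L$ is smooth in $(1/t,q,\theta)$. Therefore
\[
\mathcal P:=tP_{u_L}=p(X,-i\p_X)+R_1,\qquad p=2\tau\zeta+G\zeta^2+e^s+e^{-s}r_2(X,\Xi).
\]
Here $r_2$ is a real quadratic form in $\Xi$ and $R_1$ is a differential operator of order one. Their coefficients are bounded together with all derivatives. The formal adjoint $\mathcal P^*$ for the measure $dX$ has the same form, with the same $p$.

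To a point $z=(X,\Xi)$ with $\zeta>0$ associate $Z=(\theta,\pi,q,\mu,\rho)$, where
\[
\mu=e^s/\zeta^2,\qquad\rho=\kappa/\zeta,\qquad\pi=2\tau/\zeta+G+\mu.
\]
For bounded $Z$ we have $|\Xi|\approx\zeta\gtrsim e^{s/2}$. Parametrized by $s$, the Hamilton flow of $p$ satisfies the following equations, up to errors $O(e^{-s})$:
\begin{equation}\label{flow}
\dot\theta=0,\quad\dot\pi=\pi\,\p_qG,\quad\dot q=\tfrac12(G-\mu+\pi),\quad\dot\mu=(1+\p_qG)\mu,\quad\dot\rho=\tfrac12(\rho\,\p_qG-\nabla_\theta G).
\end{equation}
By \eqref{alt}, this system has the equilibrium $Z_*=(\theta_*,0,q_*,\mu_*,\rho_*)$, with $\mu_*=G$ and $\rho_*=\nabla_\theta G/\p_qG$. The linearization at $Z_*$ is block triangular, with diagonal blocks
\[
0,\qquad\p_qG,\qquad\begin{pmatrix}\p_qG/2&-1/2\\ G\,\p_q^2G&1+\p_qG\end{pmatrix},\qquad\p_qG/2.
\]
In both cases of \eqref{alt}, no eigenvalue has positive real part. Let $\varphi$ be the time-one map of \eqref{flow}. It follows that for every $\gamma>0$ there is a norm in which
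\begin{equation}\label{slow}
|\varphi(Z)-Z_*|\le e^\gamma|Z-Z_*|\quad\text{for }Z\text{ near }Z_*.
\end{equation}

\subsection{Wave packets}
Fix $\chi\in C_c^\infty(\R^4)$ with small support and equal to $1$ near $0$. For $a\in\mathcal S(\R^4)$ let
\[
g_{z,h}[a](X')=h^{-1}e^{i\Xi\cdot(X'-X)}\,a\big((X'-X)/\sqrt h\big)\,\chi(X'-X).
\]
We omit $a$ when $a(Y)=e^{-|Y|^2}$. Using the inner product of $L^2(dX)$, define
\[
m_\phi(z):=\max_{1/2\le h\zeta\le2}|\la\phi,g_{z,h}\ra|.
\]

\begin{lemma}\label{step}
There is $C_1\ge1$ such that the following holds for every $M$. If $\mathcal P\phi=0$, $Z$ is near $Z_*$, and $s\ge s(M)$, then there is a point $z'$ with
\begin{gather*}
|s'-s-1|+|Z'-\varphi(Z)|\le C_1e^{-s/6},\\
m_\phi(z)\le C_1m_\phi(z')+e^{-Ms}\|\phi\|_{L^2([s-1,s+2]\times\mathcal U)}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $h$ attain the maximum, so that $h\lesssim e^{-s/2}$. Let $z(\lambda)$ be the trajectory of the Hamiltonian $hp$ starting at $z$. It reaches the level $s+1$ at some $\lambda_1\approx1$. Along the way $h\zeta\approx1$, and $h\Xi$ and $h^2e^s$ remain bounded.

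We solve $i\p_\lambda g=h\mathcal P^*g$ approximately, in the form
\[
g=e^{i\alpha(\lambda)}g_{z(\lambda),h}[a(\lambda)],\qquad\alpha'=\Xi\cdot\frac{dX}{d\lambda}-hp,\qquad g(0)=g_{z,h}.
\]
Expand the coefficients about $X(\lambda)$ in the variable $Y=(X'-X(\lambda))/\sqrt h$. The terms of order $h^{-1}$ cancel by the choice of $\alpha$, and those of order $h^{-1/2}$ cancel by Hamilton's equations. What remains is
\[
i\p_\lambda a=(\mathcal Q_0+h^{1/2}\mathcal Q_1+h\mathcal Q_2+\dots)a.
\]
The $\mathcal Q_j$ are polynomials in $(Y,-i\p_Y)$ with bounded coefficients. Moreover $\mathcal Q_0$ is a real quadratic Hamiltonian plus a scalar, so its propagator is uniformly bounded on $\mathcal S$. Duhamel's formula then yields $a=\sum_{j\le n}h^{j/2}a_j$, with each $a_j$ bounded in $\mathcal S$, for which the error in the equation for $g$ is $O_n(h^{n/2})$ in $L^2$. Since $\la\phi,\mathcal P^*g\ra=0$,
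\[
m_\phi(z)\le|\la\phi,g(\lambda_1)\ra|+C_nh^{n/2}\|\phi\|_{L^2([s-1,s+2]\times\mathcal U)}.
\]

Rewrite $g(\lambda_1)$ with the parameter $h'=1/\zeta(\lambda_1)\approx h$. By the inversion formula for the Gaussian window, its profile equals
\[
\int c(Y_0,\Upsilon)\,e^{i\Upsilon\cdot(Y-Y_0)}e^{-|Y-Y_0|^2}\,dY_0\,d\Upsilon,
\]
where $c$ is bounded in $\mathcal S$. We have $\|c\|_{L^1}\le C+C_n\sqrt h$, with $C$ independent of $n$. Discarding the region $|(Y_0,\Upsilon)|\ge h^{-1/6}$ and recentering the cutoffs cost $O_n(h^n)$ in $L^2$.

The rest is a superposition of packets $g_{z',h'}$ whose centers satisfy
\[
|X'-X(\lambda_1)|+h|\Xi'-\Xi(\lambda_1)|\lesssim h^{1/3}\lesssim e^{-s/6}.
\]
Choose the center with the largest pairing against $\phi$. Then take $n$ large in terms of $M$, and $s$ large in terms of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{unst}}
Let $K$ be a large integer, let $s_0\geq K$ be an integer that is large in terms of $K$, and set $T=e^{s_0}$. The exponents $C_2,C_3,C_4$ below do not depend on $K$ or $s_0$.

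{\bf Step 1: a linear solution.} Choose $z_0=(X_0,\Xi_0)$ with $X_0=(s_0,q_*,\theta_*)$, $\mu=\mu_*+T^{-1}$, $\rho=\rho_*$, $\pi=O(T^{-1})$ and $p(z_0)=0$. Then $h:=1/\zeta_0$ satisfies $T^{-1}\le h\lesssim T^{-1/2}$.

Near $X_0$, $h^2\mathcal P$ is a semiclassical operator with uniformly smooth coefficients, and $h\p_\tau p(z_0)\approx2$. The WKB method gives a function $e^{i\Sigma/h}a$, defined for $|s-s_0|\le c$ and supported near $(q_*,\theta_*)$, that solves the equation up to $O(h^\infty)$. Here $\Sigma$ and $a$ are uniformly smooth, $\Sigma$ is real, $d\Sigma(X_0)=h\Xi_0$, and $a(X_0)=1$.

Let $\phi$ solve $P_{u_L}\phi=0$ with the same Cauchy data at $t=T$. By \eqref{poly} and Duhamel's formula, it differs from the WKB solution by $O(h^\infty)$. Hence
\[
m_\phi(z_0)\ge h\,\Big|\int e^{i\Sigma''(X_0)(Y,Y)/2-|Y|^2}dY+o(1)\Big|\gtrsim T^{-1},\qquad\|\p^{\le1}\phi(T)\|_{H^n}\lesssim_nT^{n+2}.
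\]
Passing to the real or imaginary part, we may assume that $\phi$ is real. By \eqref{poly}, $\|\phi\|_{L^2([s-1,s+2]\times\mathcal U)}\lesssim e^{C_2s}$ for $s\ge s_0$.

{\bf Step 2: iteration.} Apply Lemma \ref{step} with $M=C_2+2+\log C_1$ successively, to obtain $z_1,\dots,z_J$ with $J=Ks_0$. Take $\gamma=1/(12K)$ in \eqref{slow}. By induction,
\[
s_j=s_0+j+O(1),\qquad|Z_j-Z_*|\lesssim_Ke^{\gamma J}e^{-s_0/6}=e^{-s_0/12},
\]
so the lemma does apply at each step. The accumulated error is bounded by
\[
C\sum_{j}C_1^je^{(C_2-M)(s_0+j)}\lesssim T^{-2}.
\]
With $\overline t:=e^{s_J}\approx T^{K+1}$, we conclude that
\begin{equation}\label{lower}
m_\phi(z_J)\gtrsim C_1^{-J}T^{-1}\gtrsim\overline t^{\,-C_3}.
\end{equation}

{\bf Step 3: the nonlinear solution.} Let $\e=\overline t^{\,-L}$, and solve \eqref{sys} with Klein-Gordon data $\e(\phi,\phi_t)(0)$. These data are supported in $\{|x|\le CT\}$. By \eqref{poly}, their $H^n$ norms are $O_n(\e T^{C'(n)})$. For fixed $L>0$ they therefore tend to $0$ in $\mathcal S$ as $K\to\infty$.

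Let $K$ be large and $t\le2\overline t$. As long as $\|\p\tu\|_{H^3}\le\overline t^{\,-1}$, the energy inequalities for $v$, for $\tu$, and for $P_{u_L}(v-\e\phi)=\tu\LL v$ give successively
\[
\|U\|_{H^3}\lesssim\e\,\overline t^{\,C_4},\qquad\|\p\tu\|_{H^3}\lesssim\e^2\overline t^{\,C_4},\qquad\|v-\e\phi\|_{L^2}\lesssim\e^3\overline t^{\,C_4}.
\]
Fix $L=C_3+C_4+1$. By continuity, the solution exists and is smooth on $[0,2\overline t]$. By \eqref{lower}, $m_v(z_J)\gtrsim\overline t^{\,-L-C_3}$.

Finally, integrate by parts repeatedly in $q$ in the pairing $\la v,g_{z_J,h}\ra$, stopping when $k$ derivatives have fallen on $v$. A derivative on $v$ gains a factor $h$, and a derivative on the amplitude gains $h^{1/2}$. Since $h\lesssim\overline t^{\,-1/2}$,
\[
m_v(z_J)\lesssim_k\overline t^{\,-k/2}\sup_{t\le2\overline t}\|v(t)\|_{H^k}.
\]
Theorem \ref{unst} follows, with $C=L+C_3$ and $t_n=2\overline t$, by letting $K\to\infty$. \qed

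\end{document}
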